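\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,longtable}
\newcommand\g{\mathfrak g}
\renewcommand\l{\mathfrak l}
\renewcommand\a{\mathfrak a}
\renewcommand\b{\mathfrak b}
\newcommand\n{\mathfrak n}
\newcommand\z{\mathfrak z}
\newcommand\X{\mathfrak X}
\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\tG{\widetilde G}
\newcommand\SL{\operatorname{SL}}
\newcommand\GL{\operatorname{GL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\Hom{\operatorname{Hom}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
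\newtheorem{Ex}[Thm]{Example}
\newtheorem{defi}[Thm]{Definition}
\newtheorem{Prob}[Thm]{Problem}
\numberwithin{equation}{section}
\title{Birational types of large irreducible modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $G$ be a connected reductive group and $W$ a generically free
$G$-module. We prove that every faithful irreducible $G$-module of
sufficiently large dimension is equivariantly birational to the sum of
$W$ and a trivial module. For semisimple $G$ it follows that, with
finitely many exceptions, a generically free module is determined
birationally by its dimension, and its field of invariants is rational
as soon as it is stably rational. As an application, the moduli space of
hypersurfaces of degree $d$ in $\PP^{n-1}$ is rational for all large $d$
prime to $n$, and for all large $d$ if $n=4,5,7$.
\end{abstract}
\maketitle

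\section{Introduction}
All varieties and groups are defined over $\C$, and $G$ is a connected
reductive group.

Many constructions of invariant theory are easy when one may take direct
sums of modules and hard inside a single irreducible module. The
embedding of a homogeneous space into a module is one of them. Its
irreducible version was studied by Losev, \cite{Losev}, who obtained the
necessary room by letting the highest weight grow. Here we ask the
corresponding question about the module as a whole. It belongs to the
following problem of Vinberg, see \cite{RY}.

\begin{Prob}\label{Prob:1}
Classify $G$-modules up to equivariant birational isomorphism.
\end{Prob}

The birational type of a module $V$ determines the field $\C(V)^G$, so
the problem is tied to the rationality problem for fields of invariants,
see \cite{Dolgachev,CTS}. The main case is singled out by the next
definition.

\begin{defi}
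An action on an irreducible variety is {\it generically free} if all
points of a dense open subset have trivial stabilizers.
\end{defi}

By the no-name lemma (Lemma \ref{Lem:noname} below), any two generically
free modules become birationally isomorphic after adding trivial
summands. Katsylo, \cite{Katsylo3}, conjectured that no summands are
needed when the dimensions are equal. Reichstein and Youssin, \cite{RY},
found counterexamples for finite groups. The no-name lemma settles the
question for sufficiently reducible modules, but for an irreducible
module it gives only stable information.

Accordingly, rationality of $\C(V)^G$ for irreducible $V$ has been proved
series by series. Binary forms were treated by Katsylo and Bogomolov,
\cite{Katsylo1,BK}. Ternary forms of large degree were treated by
Shepherd-Barron, \cite{SB}, by Katsylo, \cite{Katsylo2}, and finally,
with the aid of a computer, by B\"ohning and Graf von Bothmer, \cite{BB}.
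Ma, \cite{Ma}, dealt with many modules over $\SL_2\times\SL_2$. In higher
rank there are bounds for the number of variables that have to be
adjoined to $\C(V)^G$, \cite{BBB}. Our main result applies to all groups
and all large highest weights.

\begin{Thm}\label{Thm:1}
Let $W$ be a generically free $G$-module. Then every faithful irreducible
$G$-module $V$ of sufficiently large dimension is $G$-equivariantly
birational to $W\oplus\C^{\dim V-\dim W}$, where $G$ acts trivially on the
second summand.
\end{Thm}

Faithfulness is no real restriction, since the images of $G$ in its
irreducible modules fall into finitely many isomorphism classes. For
semisimple groups we deduce that Katsylo's conjecture holds in all but
finitely many dimensions.

\begin{Thm}\label{Thm:2}
Let $G$ be semisimple. There is a number $n(G)$ such that any two
generically free $G$-modules of the same dimension $n\geqslant n(G)$ are
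$G$-equivariantly birational. Moreover, the following conditions are
equivalent.
\begin{itemize}
\item[(a)] $\C(V)^G$ is stably rational for some generically free module $V$.
\item[(b)] $\C(V)^G$ is rational for all but finitely many generically free
modules $V$.
\end{itemize}
\end{Thm}

Condition (a) is known for $\SL_n$, $\Sp_{2n}$, $\SO_n$, $G_2$, and for
$\PGL_n$ with $n\mid420$, see \cite{CTS,BL}. The most classical case of
Theorem \ref{Thm:1} is that of forms in $n$ variables.

\begin{Cor}\label{Cor:1}
For every $n\geqslant2$ there is $d(n)$ such that the moduli space of
hypersurfaces of degree $d\geqslant d(n)$ in $\PP^{n-1}$ is rational
whenever it is stably rational. In particular, for $d\geqslant d(n)$ it is
rational in each of the following cases:
\begin{itemize}
\item[(a)] $d$ is prime to $n$;
\item[(b)] $n$ divides both $d$ and $420$;
\item[(c)] $n\in\{2,3,4,5,7\}$.
\end{itemize}
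\end{Cor}

For $n\leqslant3$ this is contained in the papers quoted above. We do not
compute the bounds in these statements, and we prove nothing new about
stable rationality itself.

The proof uses the double bundle method of Bogomolov and Katsylo,
\cite{BK}. It requires a nondegenerate equivariant bilinear map
$V\times U\to U'$ with $\dim U'=\dim U-1$. As in \cite{Katsylo2}, we take
for $U'$ a sum of irreducible modules chosen so that the dimensions fit.
There are two new points. We realize the dual of $U'$ by differential
operators on a flag variety, which makes nondegeneracy automatic. And we
show that the dimensions can always be made to fit.

Sections \ref{SECTION_Thm1} and \ref{SECTION_Thm2} contain the proofs of
the two theorems. Corollary \ref{Cor:1} and other applications are
derived in Section \ref{SECTION_Examples}.

\section{Notation and conventions}
\begin{longtable}{p{2.6cm} p{9.2cm}}
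$\tG$ & the simply connected cover of $[G,G]$.\\
$T,B,B^-$ & a maximal torus of $\tG$ and two opposite Borel subgroups
containing it.\\
$\X$, $\X_\R$ & the character lattice of $T$ and $\X\otimes\R$.\\
$\Delta^+$, $\rho$ & the set of roots of $B$ and their half-sum.\\
$\omega_i$, $\lambda_i$ & the fundamental weights and the coordinates of a
weight $\lambda=\sum\lambda_i\omega_i$.\\
$V(\lambda)$, $V_L(\lambda)$ & the irreducible modules of highest weight
$\lambda$ over $\tG$ and over a Levi subgroup $L$.\\
$S^{\leqslant j}(M)$ & the part of degree at most $j$ of the symmetric
algebra $S(M)$.\\
$\PP(U)$ & the space of lines in $U$.\\
$Y\sim Y'$ & the $G$-varieties $Y,Y'$ are equivariantly birational.
\end{longtable}

A summand $\C^r$ always carries the trivial action. We use the no-name
lemma in the following form, see \cite{BK,CTS}.

\begin{Lem}\label{Lem:noname}
Let a linear algebraic group act generically freely on $Y$. Then every
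equivariant vector bundle of rank $r$ on $Y$ is equivariantly isomorphic,
over a dense stable open subset $Y^0$, to $Y^0\times\C^r$.
\end{Lem}

If $W,W'$ are generically free modules, we may apply the lemma to both
projections of $W\oplus W'$. This gives
\begin{equation}\label{eq:swap}
W'\oplus\C^r\sim W\oplus\C^{r+\dim W'-\dim W}
\qquad\text{for }r\geqslant\dim W.
\end{equation}

\section{Proof of Theorem \ref{Thm:1}}\label{SECTION_Thm1}
Fix a nonempty set $I$ of nodes of the Dynkin diagram and a dominant
weight $\eta$ with $\eta_i=0$ for $i\in I$. Put
$$\X_I=\bigoplus_{i\in I}\Z\omega_i,\qquad \z=\X_I\otimes\R,\qquad
\omega=\sum_{i\in I}\omega_i.$$
For $\nu\in\X_I$ we write $\nu\gg0$ if all $\nu_i$, $i\in I$, are
sufficiently large.

Let $L\supset T$ be the Levi subgroup whose simple roots are those outside
$I$. Let $\n$ be the sum of the positive root spaces not contained in its
Lie algebra $\l$. Put $P=LB^-$, $X=\tG/P$ and $N=\dim X=\dim\n$. For an
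$L$-dominant weight $\zeta$ let $\cE_\zeta$ be the homogeneous vector
bundle on $X$ with fiber $V_L(\zeta)$. It is a line bundle if
$\zeta\in\X_I$, and $\cE_\omega$ is very ample. The tangent space of $X$ at
the base point is the $L$-module $\n$.

By the Borel--Weil--Bott theorem, \cite{Bott}, if $\zeta$ is dominant, then
$H^0(X,\cE_\zeta)=V(\zeta)$ and the higher cohomology vanishes. For every
$L$-dominant $\zeta$ one has
$$\chi(X,\cE_\zeta)=\Pi(\zeta+\rho),\qquad
\Pi(\zeta):=\prod_{\alpha\in\Delta^+}
\frac{\langle\zeta,\alpha^\vee\rangle}{\langle\rho,\alpha^\vee\rangle}.$$

The theorem is a consequence of the following proposition.

\begin{Prop}\label{Prop:main}
Let $m\in\N$, and let $\lambda\in\eta+\X_I$ satisfy $\lambda-\eta\gg0$. Then
there exist
\begin{itemize}
\item a weight $\mu\in\X_I$ in the root lattice, with $\mu-m\omega$ dominant,
\item a dense $\tG$-stable open subset $Y\subset\PP(V(\mu))$,
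\item a $\tG$-stable vector subbundle $\cF\subset Y\times V(\lambda)^*$ of rank
at least $m$,
\end{itemize}
such that the projection $\cF\to V(\lambda)^*$ is birational.
\end{Prop}

\begin{proof}[Proof of Theorem \ref{Thm:1}]
Suppose that there is a sequence of counterexamples whose dimensions tend
to infinity. As $\tG$-modules we write them in the form $V(\lambda)^*$.
After passing to a subsequence, the coordinates $\lambda_i$ tend to infinity
for $i$ in a nonempty set $I$, and the others are constant. So
$\lambda\in\eta+\X_I$ for a fixed $\eta$. The center $Z(G)$ has only finitely
many faithful characters, so we may assume that the central character is
also constant.

Let $K$ be the kernel of the action of $G$ on $X$. It is the product of
$Z(G)$ and the simple factors of $G$ that do not meet $I$. Hence all members
of the sequence restrict to multiples of one and the same irreducible
$K$-module. Let $V_1$ be the first member and $W_1=V_1^{\oplus\dim V_1}$. This
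module is generically free because $V_1$ is faithful.

Choose $m\geqslant\max(2\dim G+2,\ \dim W_1+\dim W)$ and apply Proposition
\ref{Prop:main} to a distant member $V$. Since $\mu$ is in the root lattice,
$U=V(\mu)$ is a $G/K$-module. The center acts on $V$ by scalars, so $\cF$ is
$G$-stable and $V\sim\cF$.

We claim that $G/K$ acts generically freely on $\PP(U)$. Let $g\in G/K$,
$g\ne1$, and put $k=\dim G+1$. Choose $x_1,\ldots,x_k\in X$ such that the $2k$
points $x_i,gx_i$ are distinct. As $\mu-2k\omega$ is dominant, sections of
$\cE_\mu$ take arbitrary values at these points. For a section in a given
eigenspace of $g$ the value at $gx_i$ is determined by that at $x_i$. So all
eigenspaces of $g$ in $U$ have codimension greater than $\dim G$. Therefore
the variety of pairs $(g,y)$ with $g\ne1$ and $gy=y$ does not dominate
$\PP(U)$, as claimed.

Thus Lemma \ref{Lem:noname} applies to the $G/K$-bundles $\Hom_K(W_1,\cF)$
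and $\Hom_K(\cF,W_1)$. Take a point $y$ over which both are trivialized. By
the choice of $m$, there are $K$-homomorphisms $W_1\to\cF_y\to W_1$ whose
composition is the identity. They extend to invariant sections of the two
bundles. So, after shrinking $Y$, the $G$-bundle $Y\times W_1$ is a direct
summand of $\cF$.

Now $\cF$ is a $G$-vector bundle over the generically free variety
$Y\times W_1$. Apply Lemma \ref{Lem:noname} to it, and then to the bundle
$W_1\times U\to W_1$. We get
$$V\sim\PP(U)\times W_1\times\C^r\sim W_1\oplus\C^{r+\dim U-1}$$
with $r\geqslant\dim W$. By (\ref{eq:swap}), $V$ is not a counterexample.
\end{proof}

The proof of Proposition \ref{Prop:main} has three parts. First we give a
criterion for a space of linear maps $V(\mu)\to V(\lambda)$ to produce the
bundle $\cF$. Then we check that spaces of differential operators satisfy
it, provided their dimension is exactly $\dim V(\mu)-1$. The longest part
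is to find a submodule of this dimension.

The criterion is proved by a dimension count of the kind used for
1-generic matrices, cf. \cite{Eisenbud}.

\begin{Lem}\label{Lem:double}
Let $U,V$ be $\tG$-modules and $\cD\subset\Hom(U,V^*)$ a submodule of
dimension $\dim U-1$. Suppose that there is a subspace $\cD_0\subset\cD$ such
that
\begin{enumerate}
\item every nonzero element of $\cD_0$ is injective;
\item $\dim\ker D\leqslant\dim\cD_0$ for every nonzero $D\in\cD$.
\end{enumerate}
Let $Y\subset\PP(U)$ be the open set where $\dim\cD u$ is maximal, and
$\cF\subset Y\times V$ the bundle with fibers $(\cD u)^\perp$. Then
$\cF\to V$ is birational.
\end{Lem}
\begin{proof}
Put $d=\dim\cD=\dim\PP(U)$ and $s=\dim\cD_0$. The noninjective maps form a
closed subset $Z\subset\PP(\cD)$. It does not meet $\PP(\cD_0)$, so
$\dim Z\leqslant d-1-s$.

Consider the pairs $([D],f)\in\PP(\cD)\times V$ with $f\circ D=0$. Those with
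$[D]\notin Z$ form a set of dimension at most
$(d-1)+\dim V-\dim U=\dim V-2$. By (2), those with $[D]\in Z$ form a set of
dimension at most $(d-1-s)+\dim V-\dim U+s$, which is the same number. So
for general $f$ the $d$ linear equations $\langle f,\cD u\rangle=0$ on $u$ are
independent and have a unique solution in $\PP(U)$. Hence the variety
$$\mathcal I=\{([u],f)\in\PP(U)\times V\mid\langle f,\cD u\rangle=0\}$$
has an open subset $\mathcal I_1$ that projects isomorphically onto a dense
open subset of $V$.

Suppose that the image of $\mathcal I_1$ in $\PP(U)$ has codimension $c>0$.
For a general point $[u]$ of this image we have
$\dim(\cD u)^\perp\geqslant\dim V-(d-c)$. So the maps $D\in\cD$ with $Du=0$ form
a space of dimension at least $c$. The variety of pairs $([D],[u])$ with
$Du=0$ then has dimension at least $(d-c)+(c-1)=d-1$. On the other hand,
its projection to $Z$ shows that its dimension is at most
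$(d-1-s)+(s-1)=d-2$.

This contradiction shows that $\mathcal I_1$ meets $\cF$. Both are
irreducible open subsets of $\mathcal I$, and the lemma follows.
\end{proof}

\begin{Lem}\label{Lem:kernel}
Let $\mu\in\X_I$ and let $\mu-j\omega$ be dominant, where $j\geqslant 0$. Let
$D$ be a nonzero differential operator of order at most $j$ from $\cE_\mu$
to a vector bundle on $X$. Then the kernel of $D$ in $V(\mu)$ has dimension
at most $\dim V(\mu)-\dim V(\mu-j\omega)$.
\end{Lem}
\begin{proof}
Let $i\leqslant j$ be the order of $D$ and $\sigma$ its principal symbol.
Choose a point $x$ and a nonzero covector at $x$ on which $\sigma$ does not
vanish. Trivialize all bundles near $x$. Since $\cE_\omega$ is very ample, it
has a section $z$ that vanishes at $x$ and has this covector as its
differential.

It is enough to show that $D$ is injective on $z^jV(\mu-j\omega)$. In the
local ring at $x$, a nonzero element of this space has the form $z^kv$, where
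$k\geqslant j$ and $v$ is not divisible by $z$. We have
$$D(z^kv)\equiv k(k-1)\cdots(k-i+1)\,z^{k-i}v\,\sigma(dz)\pmod{z^{k-i+1}}.$$
One of the components of $\sigma(dz)$ is invertible, so $D(z^kv)\ne0$.
\end{proof}

Let $\Gamma\subset\X$ be the set of highest weights of the $L$-module
$S(\n)$. It is a nonzero finitely generated monoid. Define polynomials on
$\z$ by
$$p(\nu)=\Pi(\nu+\rho),\qquad h_\xi(\nu)=\Pi(\nu+\eta+\xi+\rho).$$
For $\nu\gg0$ and $\xi\in\Gamma$ their values are $\dim V(\nu)$ and
$\dim V(\nu+\eta+\xi)$. For a finite set $\Xi\subset\Gamma$ put
$h(\Xi)=\sum_{\xi\in\Xi}h_\xi$. The next proposition is the arithmetic core of
the proof.

\begin{Prop}\label{Prop:count}
There exist an integer $q>0$ and a set $\Theta$ of representatives of
$\X_I/(q+1)\X_I$ with the following properties.
\begin{enumerate}
\item $q\X_I$ and $\Theta$ are contained in the root lattice.
\item For every $\theta\in\Theta$ there is a finite subset $\Xi\subset\Gamma$
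containing $0$ such that $h(\Xi)(\nu)=p(q\nu+\theta)-1$ for all $\nu\in\z$.
\end{enumerate}
\end{Prop}

\begin{proof}[Proof of Proposition \ref{Prop:main}]
Write $\lambda-\eta=(q+1)\nu+\theta$ with $\theta\in\Theta$. As $\Theta$ is finite,
we may regard $\theta$ and the corresponding set $\Xi$ as fixed, while
$\nu\gg0$. Put $\mu=q\nu+\theta$, so that $\lambda=\mu+\nu+\eta$. Choose $j$ such
that all elements of $\Xi$ are highest weights of $S^{\leqslant j}(\n)$.

Differential operators of order at most $j$ from $\cE_\mu$ to $\cE_\lambda$ are
the sections of a homogeneous vector bundle. The order filtration of this
bundle has quotients $S^i(TX)\otimes\cE_{\nu+\eta}$, $0\leqslant i\leqslant j$. So
its composition factors are the bundles $\cE_{\nu+\zeta}$, where $\zeta$ runs over
the highest weights of $S^{\leqslant j}(\n)\otimes V_L(\eta)$, with multiplicities.
For $\nu\gg0$ all $\nu+\zeta$ are dominant. Then the factors have no higher
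cohomology, and the module of global operators is $\bigoplus_\zeta V(\nu+\zeta)$.

The distinct weights $\eta+\xi$, $\xi\in\Xi$, occur among the $\zeta$. Hence there
is a module of operators
$$\cD\cong\bigoplus_{\xi\in\Xi}V(\nu+\eta+\xi)$$
that contains the module $\cD_0=H^0(X,\cE_{\nu+\eta})$ of operators of order zero.
By Proposition \ref{Prop:count}, $\dim\cD=\dim V(\mu)-1$. By Lemma
\ref{Lem:kernel}, $\cD$ embeds into $\Hom(V(\mu),V(\lambda))$, nonzero elements of
$\cD_0$ are injective, and
$$\dim\ker D\leqslant p(\mu)-p(\mu-j\omega)\qquad\text{for }0\ne D\in\cD.$$

The polynomial $p$ is a product of $N$ nonconstant affine functions of the
$\nu_i$ with nonnegative coefficients. So both $p(\mu)/p(\nu)$ and
$p(\mu-j\omega)/p(\nu)$ tend to $q^N$ as $\min_{i\in I}\nu_i\to\infty$. For $\nu\gg0$
we obtain
$$p(\mu)-p(\mu-j\omega)\leqslant p(\nu)\leqslant\dim\cD_0.$$
Thus Lemma \ref{Lem:double} applies to $U=V(\mu)$ and $V=V(\lambda)^*$. The rank of
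the resulting bundle is
$$\dim V(\lambda)-p(\mu)+1\geqslant p(\mu+\nu)-p(\mu)+1\geqslant p(\nu),$$
since $p$ has nonnegative coefficients and $p(0)=1$. For $\nu\gg0$ this rank
is at least $m$, and $\mu-m\omega$ is dominant.
\end{proof}

It remains to prove Proposition \ref{Prop:count}. Write $\Pi=\Pi_L\Pi_\n$,
where the two factors are the products over the roots of $\l$ and of $\n$.
The factor $\Pi_L$ is invariant under translations by $\z$, and
$\Pi_L(\xi+\rho)=\dim V_L(\xi)$ for $L$-dominant $\xi$. For $\xi\in\X_\R$ define a
polynomial on $\z$ by
$$\phi_\xi(\nu)=\Pi_\n(\nu+\xi).$$
Then
\begin{equation}\label{eq:phi}
p=\phi_\rho,\qquad h_\xi=\Pi_L(\eta+\xi+\rho)\,\phi_{\eta+\xi+\rho},\qquad
\phi_\xi(R\nu)=R^N\phi_{\xi/R}(\nu).
\end{equation}

Let $\cH$ be the real span of all $\phi_\xi$. This finite-dimensional space is
stable under dilations and translations. So it is stable under
differentiation and contains the constants. Let $\cC$ and $\a$ be the convex
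cone and the subspace of $\X_\R$ generated by $\Gamma$. Let $\cH_0$ be the span of
the $\phi_\xi$ with $\xi\in\a$ or, equivalently, with $\xi\in\cC$.

The next two lemmas solve a real version of Proposition \ref{Prop:count}.

\begin{Lem}\label{Lem:interior}
Let $\kappa\in\X_I$ and $\kappa_i>0$ for all $i\in I$. Then $\phi_\kappa\in\cH_0$, and
$\phi_\kappa$ is an interior point, relative to $\cH_0$, of the convex cone
generated by the $\phi_\xi$, $\xi\in\cC$.
\end{Lem}
\begin{proof}
For a positive integer $R$ let $M_R$ be the $P$-module $V(R\kappa)^*$ twisted by
the character $R\kappa$. It is generated over $\n$ by its lowest vector, which is
$L$-invariant. So, as an $L$-module, it is a quotient of $S(\n)$. It contains a
copy of $S^{\leqslant R}(\n)$, because sections of $\cE_{R\kappa}$ have arbitrary
$R$-jets at the base point.

Let $w_\xi$ be the dimension of the isotypic component of type $V_L(\xi)$ in $M_R$,
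divided by $\dim M_R$. The bundle with fiber $M_R$ is
$V(R\kappa)^*\otimes\cE_{R\kappa}$. Tensor it with $\cE_\nu$ and compute the Euler
characteristic from the composition factors. This gives
$\phi_{R\kappa+\rho}=\sum_\xi w_\xi\phi_{\xi+\rho}$. Here $\sum w_\xi=1$, and the points
$\xi/R$ with $w_\xi\neq0$ lie in a compact subset of $\cC$ independent of $R$. By
(\ref{eq:phi}),
\begin{equation}\label{eq:limit}
\phi_\kappa=\lim_{R\to\infty}\sum_\xi w_\xi\,\phi_{\xi/R}.
\end{equation}
In particular, $\phi_\kappa\in\cH_0$.

Let $\ell$ be a nonzero linear function on $\cH_0$ such that $F(\xi):=\ell(\phi_\xi)$
is nonnegative on $\cC$. We have to show that $\ell(\phi_\kappa)>0$. The function $F$
is a nonzero polynomial on $\a$ of degree at most $N$. Choose a nonzero
$\gamma\in\Gamma$ at which its top degree part does not vanish. Let $v\in S^e(\n)$ be
a highest vector of weight $\gamma$, and put $\varepsilon=1/(2Ne)$. Since $F$ has at
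most $N$ zeros on any line parallel to $\gamma$, there is $c>0$ such that
$$\sum_{k=0}^NF(\xi+k\varepsilon\gamma)\geqslant c$$
for all $\xi$ in the compact set above.

Let $R$ be divisible by $2Ne$. For $0\leqslant k\leqslant N$, multiplication by
$v^{k\varepsilon R}$ embeds the space of highest vectors of weight $\xi$ in
$S^{\leqslant R/2}(\n)$ into that of weight $\xi+k\varepsilon R\gamma$ in
$S^{\leqslant R}(\n)$. Also $\dim V_L(\xi+k\varepsilon R\gamma)\geqslant\dim V_L(\xi)$.
Summing over $k$, we get
$$(N+1)\sum_\xi w_\xi F(\xi/R)\geqslant c\,\frac{\dim S^{\leqslant R/2}(\n)}{\dim M_R}.$$
Both dimensions on the right grow like $R^N$. So $\ell(\phi_\kappa)>0$ by
(\ref{eq:limit}).
\end{proof}

\begin{Lem}\label{Lem:span}
$\cH_0=\cH$.
\end{Lem}
\begin{proof}
Both spaces are tensor products of the corresponding spaces for the simple
factors of $\tG$ that meet $I$. So we may assume that $\tG$ is simple. Call a
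subspace $\b\subset\X_\R$ {\it $I$-spanning} if the $\phi_\xi$, $\xi\in\b$, span $\cH$.
We must show that $\a$ is $I$-spanning. Objects attached to another set of nodes
$J$ will carry the index $J$.

{\it Step 1.} We make three general remarks.

(i) If $\z$ is $I$-spanning, then so is $\a$. Indeed, by Lemma \ref{Lem:interior},
$\phi_\kappa\in\cH_0$ for a Zariski dense set of $\kappa\in\z$, hence for all
$\kappa\in\z$.

(ii) If $J\supset I$, then a $J$-spanning subspace is $I$-spanning. Indeed, the
restriction of $\phi^J_\xi$ to $\z$ is $\Pi'(\xi)\phi_\xi$, where
$\Pi'=\Pi_L/\Pi_{L_J}$ is a nonzero polynomial. So restriction maps $\cH_J$ onto
$\cH$.

(iii) Let $\kappa\in\X_I$ be dominant. Then the difference of any two
$L$-antidominant elements of its Weyl group orbit lies in $\a$. Indeed, if
$\kappa'$ is such an element, then $-\kappa'$ is an $L$-dominant extremal weight of
$V(\kappa)^*$, hence an $L$-highest weight. The twist of $V(\kappa)^*$ by $\kappa$ is a
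quotient of $S(\n)$, so $\kappa-\kappa'\in\Gamma$.

If $\#I=1$, the polynomials $\phi_\kappa$, $\kappa\in\z$, are proportional to
$(\nu+\kappa)^N$ and span all polynomials of degree at most $N$. So (i) applies.
From now on $\#I\geqslant2$.

{\it Step 2.} Let $\tG$ be classical. We use the standard coordinates with
respect to $e_1,\ldots,e_n$, taken modulo $e_1+\cdots+e_n$ for $\SL_n$. Suppose that
they are divided into two groups $y_1,\ldots,y_r$ and $z_1,\ldots,z_{n-r}$ so that
$\z_J=\{z=0\}$ and the roots of $L_J$ are exactly those involving only the second
group. We claim that $\z_J$ is $J$-spanning.

Up to a constant factor, $\Pi_{\n_J}(y,z)=\det(f_j(y_k))_{j,k=1}^r$, with $f_j$ as in
the following table. The table also defines a monomial $f$ and an operator
$\delta$.
$$\begin{array}{c|c|c|c}
 & f_j(t) & f(t) & \delta\\ \hline
A_{n-1} & t^{j-1}\prod_l(t-z_l) & t^{n-1} & d/dt\\
B_n,\ C_n & t^{2j-1}\prod_l(t^2-z_l^2) & t^{2n-1} & d^2/dt^2\\
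D_n & t^{2j-2}\prod_l(t^2-z_l^2) & t^{2n-2} & d^2/dt^2
\end{array}$$
For fixed $z$ we have $f_j=g_j(\delta)f$ for some polynomials $g_j$. Let $\delta_k$ be
$\delta$ acting in the variable $y_k$. Then our determinant equals
$\det(g_j(\delta_k))\,f(y_1)\cdots f(y_r)$. The operator $\det(g_j(\delta_k))$ is
divisible by the Vandermonde determinant $\det(\delta_k^{j-1})$. The latter sends
$f(y_1)\cdots f(y_r)$ to a nonzero multiple of $\Pi_{\n_J}(y,0)$. So $\Pi_{\n_J}(y,z)$
is a linear combination of derivatives, hence of translates, of $\Pi_{\n_J}(y,0)$.
This proves the claim.

{\it Step 3.} Let the type be $B_n$, $C_n$ or $D_n$, and put $r=\max I$. In type
$D_n$ we may assume that $r\ne n-1$, by the symmetry of the diagram. The set $I$
divides $1,\ldots,r$ into blocks. A weight $\pm e_1\pm\cdots\pm e_r$ is
$L$-antidominant if in every block the minus signs precede the plus signs.

Unless the type is $D_n$ and $r=n$, all these weights are conjugate to
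$e_1+\cdots+e_r\in\X_I$. By (iii), $e_1,\ldots,e_r\in\a$. So $\a\supset\z_J$ for
$J=\{1,\ldots,r\}$, and we conclude by Step 2 and (ii).

In the remaining case the same argument with $\min I$ in place of $r$ gives
$e_k\in\a$ for all $k$ in the first block. Every antidominant choice of signs in
the other blocks can be completed in the first block to one with an even number
of minus signs. So (iii), applied to $e_1+\cdots+e_n$, gives $\a=\X_\R$.

{\it Step 4.} Let $\tG=\SL_n$. The set $I$ divides $1,\ldots,n$ into at least
three blocks, of sizes $n_i$. Suppose that $n_b\geqslant n/2$ for some $b$. Let $a$
and $c$ be the numbers of indices before and after the block $b$, so that
$a+c\leqslant n_b$. Call an index {\it outer} if it lies outside the block $b$ or is
among its first $c$ or last $a$ indices. Let $\b$ be the span of the differences
$e_k-e_{k'}$ with $k,k'$ outer.

Let $J\supset I$ be obtained by breaking all blocks except $b$ into single indices.
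By Step 2 and (i), $\a_J$ is $J$-spanning. As a $\GL_{n_b}$-module, $\n_J$ is a sum of
$c$ tautological, $a$ dual tautological and some trivial modules. By the Pieri
rule, a highest weight of $\GL_{n_b}$ in $S(\n_J)$ has at most $c$ positive and at
most $a$ negative entries. Hence $\a_J\subset\b$. By (ii), it is enough to check
that $\b\subset\a$.

Call indices $k,k'$ equivalent if $e_k-e_{k'}\in\a$. Suppose that $a>0$, so that
$a\in I$. The $L$-antidominant conjugates of $\omega_a$ correspond to the
$a$-element sets that are unions of final segments of blocks. Denote by $(i,k)$
the $k$-th index from the end of the block $i$. Compare two such sets that differ
by one element. By (iii), for $i\ne b$ the indices $(i,k)$ and $(b,l)$ are
equivalent whenever
\begin{equation}\label{eq:link}
0\leqslant a+1-k-l\leqslant a+c-n_i.
\end{equation}
Note that $a+c-n_i\geqslant1$, as there are at least three blocks.

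Let the block $i$ precede $b$. For $k<n_i$, both $(i,k)$ and $(i,k+1)$ are equivalent
to $(b,a-k)$. Every $(b,l)$ with $l\leqslant a$ is equivalent to
$(i,\min(n_i,a+1-l))$. So all indices before the block $b$ and its last $a$ indices
are equivalent. By the symmetry of the diagram, so are all indices after this block
and its first $c$ indices. If $a,c>0$, the two classes coincide, by (\ref{eq:link})
with $i>b$, $k=1$, $l=a$. Thus $\b\subset\a$.

{\it Step 5.} In all other cases we show that $\a=\X_\R$. The argument is a variant
of the index criterion of Andreev, Vinberg and Elashvili, \cite{AVE}. Let $x$ be a
real element of the Lie algebra of $T$ that annihilates $\a$. Let $U_L$ be the
unipotent radical of $B\cap L$, with Lie algebra $\mathfrak u_L$, and put $M=\n^*$.

The element $x$ annihilates $\C[M]^{U_L}$ and hence its fraction field
$\C(M)^{U_L}$. By Rosenlicht's theorem this field separates general $U_L$-orbits,
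see \cite{VP}. So a general $v\in M$ is annihilated by an element of
$x+\mathfrak u_L$. It is then annihilated by the semisimple part of that element,
which is $U_L$-conjugate to $x$. Thus $U_LM^x$ is dense in $M$, where $M^x$ is the
kernel of $x$. Hence $M=\mathfrak u_Lv+M^x$ for some $v\in M^x$.

The map $\mathfrak u_L\to M$, $u\mapsto uv$, commutes with $x$. Therefore the nonzero
eigenvalues of $x$ on $M$ occur, with at least the same multiplicities, on
$\mathfrak u_L$. Adding their squares, we get
\begin{equation}\label{eq:killing}
(x,x)_\g\leqslant2(x,x)_\l,
\end{equation}
where the brackets are the Killing forms of $\g=\operatorname{Lie}\tG$ and of $\l$.

The center and the simple ideals of $\l$ are mutually orthogonal for both forms. On
a simple ideal $\l'$ the ratio of the first form to the second is at least
$h^\vee(\g)/h^\vee(\l')$, where $h^\vee$ is the dual Coxeter number. If all these
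ratios exceed $2$, then (\ref{eq:killing}) forces $x=0$. This covers $\SL_n$ with all
$n_i<n/2$, and $G_2$, where $L=T$. For $F_4,E_6,E_7,E_8$ we have
$h^\vee(\g)=9,12,18,30$. Since $\#I\geqslant2$, we have $h^\vee(\l')\leqslant3,6,8,12$,
respectively.

The only case left is $\g=E_6$, $[\l,\l]=D_4$, where the ratio is $2$. Then
(\ref{eq:killing}) is an equality and $x\in[\l,\l]$. So $x$ has the same nonzero
eigenvalues on $M$ and on $\mathfrak u_L$, counted with multiplicities. The module $M$
is the sum of the three 8-dimensional irreducible modules of $D_4$. In the standard
coordinates, the sums of the fourth powers of the eigenvalues on $M$ and on
$\mathfrak u_L$ are $3(\sum x_i^2)^2$ and $6(\sum x_i^2)^2$. Again $x=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prop:count}]
By Lemmas \ref{Lem:interior} and \ref{Lem:span}, there are $\kappa\in\X_I$ and
$\xi_1,\ldots,\xi_r\in\cC$ such that $\phi_\kappa$ is an interior point, in $\cH$, of the
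cone generated by $\phi_{\xi_1},\ldots,\phi_{\xi_r}$. After a small perturbation, the
$\xi_i$ are distinct nonzero rational points in the relative interior of $\cC$. By
(\ref{eq:phi}), we may multiply $\kappa$ and all $\xi_i$ by a common positive integer
and assume that $\xi_i\in\Gamma$. Fix also a nonzero $\gamma\in\Gamma$, and norms
$|\cdot|$ on $\a$ and $\cH$.

We shall take most elements of $\Xi$ near the points $R\xi_i$, where $R$ is a large
power of $2$, and then correct the error by about $\log R$ further elements. All
constants below, including those in $O(\cdot)$, are independent of $R$.

{\it Step 1. Rescaling.} Let $N'$ be the number of positive roots of $L$ that are not
orthogonal to $\a$. For $f\in\cH$ put
$$(\tau_Rf)(\nu)=R^{-N-N'}f(R\nu),\qquad \|f\|_R=|\tau_Rf|.$$
By (\ref{eq:phi}), for $\xi\in\a$ the element $\tau_Rh_\xi$ is a polynomial function of
$\xi/R$ and $1/R$. So for $\xi,\xi'\in\a$ of norm $O(R)$ we have
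\begin{equation}\label{eq:bounds}
\|h_\xi\|_R=O(1),\qquad\|h_\xi-h_{\xi'}\|_R=O(|\xi-\xi'|/R).
\end{equation}
The $N'$ roots above pair positively with every $\xi_i$. Hence $\tau_Rh_{R\xi_i}$ tends
to a positive multiple of $\phi_{\xi_i}$ as $R\to\infty$.

These limits span $\cH$, and $\phi_\kappa$ is their linear combination with strictly
positive coefficients. By continuity, there are a power $R_0$ of $2$ and a bounded
neighborhood $\mathcal U$ of $\phi_\kappa$ with the following property.
\begin{itemize}
\item[(*)] For $R\geqslant R_0$ every $f\in\cH$ can be written as $\sum_ic_ih_{R\xi_i}$ with
real $c_i=O(\|f\|_R)$. If $\tau_Rf\in t\,\mathcal U$ for some $t>0$, one may also require
$c_i\geqslant0$.
\end{itemize}

Put $c=\prod_{\alpha\in\Delta^+}\langle\rho,\alpha^\vee\rangle$. The polynomials $p$ and
$h_\xi$, $\xi\in\Gamma$, lie in the discrete group
$\Lambda=\cH\cap c^{-1}\Z[\nu_i:i\in I]$. By (*), the subgroup $\Lambda_0$ generated by the
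$h_\xi$, $\xi\in\Gamma$, has finite index in $\Lambda$. Let $g>0$ be a common multiple of this
index and the index of the root lattice in $\X$.

{\it Step 2. Approximation.} Let $\tau_Rf\in t\,\mathcal U$ with $0<t\leqslant2\sqrt R$. By
(*), $f=\sum c_ih_{R\xi_i}$ with $0\leqslant c_i\leqslant C_1\sqrt R$ for a constant $C_1$. For
large $R$ the points
$$R\xi_i+k\gamma,\qquad 1\leqslant i\leqslant r,\quad 1\leqslant k\leqslant C_1\sqrt R,$$
with $k$ an integer, are distinct and nonzero. Let $\Omega\subset\Gamma$ be the set of these
points, and $\Xi_1\subset\Omega$ the subset given by $k\leqslant c_i$. By (\ref{eq:bounds}),
\begin{equation}\label{eq:approx}
\|f-h(\Xi_1)\|_R\leqslant C
\end{equation}
for a constant $C$ independent of $f$. Indeed, rounding the $c_i$ costs $O(1)$, and each of
the $O(\sqrt R)$ shifts by $k\gamma$ costs $O(1/\sqrt R)$.

{\it Step 3. Correction terms.} We claim that there is a list $\mathcal L$ of $O(\log R)$
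polynomials $\pm h_\xi$, with $\xi\in\Gamma$, $|\xi|=O(R)$ and repetitions allowed, such that
every $f\in\Lambda_0$ with $\|f\|_R\leqslant C$ is the sum of a sublist.

Write $f$ as in (*) and subtract $\sum\lfloor c_i\rfloor h_{R\xi_i}$. The remainder has
$\|\cdot\|_R$-norm at most $\sum_i\|h_{R\xi_i}\|_R$. This is bounded by a constant that does
not depend on $f$. Since $\tau_{R/2}=\tau_{1/2}\tau_R$, the $\|\cdot\|_{R/2}$-norm of the
remainder is also bounded by such a constant. Repeat the operation with
$R/2,R/4,\ldots,R_0$. The integer coefficients are bounded uniformly over all stages.

The last remainder lies in a fixed bounded, hence finite, subset of $\Lambda_0$. Express each
element of that subset as a sum of terms $\pm h_\xi$, once and for all. Let $\mathcal L$ consist
of all these terms and of a sufficiently large constant number of copies of $\pm h_{R'\xi_i}$
for all $i$ and $R'=R_0,2R_0,\ldots,R$. This proves the claim.

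{\it Step 4. Removing signs and repetitions.} The map $\xi\mapsto h_\xi$ is polynomial of
degree at most $d=\#\Delta^+$. So it is annihilated by the product of the difference operators
with steps $s\gamma,2s\gamma,\ldots,2^ds\gamma$, for any $s$. This gives Prouhet's identity
$$h_\xi=\sum_{k=1}^{2^{d+1}-1}\epsilon_k\,h_{\xi+ks\gamma},\qquad\epsilon_k=\pm1.$$
Consequently every term $l$ of $\mathcal L$ equals $h(S_l^+)-h(S_l^-)$ for two disjoint subsets
$S_l^\pm\subset\Gamma$ of bounded cardinality, which depend on a positive integer $s$.

We choose $s\leqslant R$ for one term after another so that all the sets $S_l^\pm$ are pairwise
disjoint and miss $\Omega\cup\{0\}$. This is possible for large $R$. Indeed, at each stage there
are $O(\sqrt R)$ points to avoid, and each of them excludes fewer than $2^{d+1}$ values of $s$.
Put $\Xi_0=\{0\}\cup\bigcup_lS_l^-$. By (\ref{eq:bounds}), $\|h(\Xi_0)\|_R=O(\log R)$.

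{\it Step 5. Conclusion.} Let $q$ be the least positive multiple of $g$ with
$q^N\geqslant R^{N'+1/2}$, and put $t=q^NR^{-N'}$. For large $R$ we have
$\sqrt R\leqslant t\leqslant2\sqrt R$. Set
$$\Theta=\Big\{qR\kappa+g\sum_{i\in I}k_i\omega_i\ \Big|\ k_i\in\{0,1,\ldots,q\}\Big\}.$$
Since $g$ is prime to $q+1$, this is a set of representatives of $\X_I/(q+1)\X_I$. Both $q$ and
all $\theta\in\Theta$ are divisible by $g$, which gives assertion (1).

Fix $\theta\in\Theta$ and put $F(\nu)=p(q\nu+\theta)-1$. By (\ref{eq:phi}),
$F=q^N\phi_{(\theta+\rho)/q}-1\in\cH$. The polynomial $p-1$ has no constant term, so
$F\in g\Lambda\subset\Lambda_0$. Further, $(\theta+\rho)/(qR)=\kappa+O(1/R)$ uniformly in $\theta$.
Therefore
$$\tau_R\big(F-h(\Xi_0)\big)=t\,\phi_{(\theta+\rho)/(qR)}+O(\log R)$$
lies in $t\,\mathcal U$ for all $\theta\in\Theta$, once $R$ is large enough. Fix such an $R$.

By (\ref{eq:approx}), there is $\Xi_1\subset\Omega$ such that the element $F-h(\Xi_0)-h(\Xi_1)$ of
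$\Lambda_0$ has $\|\cdot\|_R$-norm at most $C$. By Step 3, it is the sum of a sublist of
$\mathcal L$. For every term $l$ of this sublist, replace $S_l^-$ by $S_l^+$ in $\Xi_0\cup\Xi_1$.
The resulting set $\Xi$ contains $0$ and satisfies $h(\Xi)=F$.
\end{proof}

\section{Proof of Theorem \ref{Thm:2}}\label{SECTION_Thm2}
Now $G$ is semisimple. So it has finitely many quotient groups and finitely many
modules of each dimension. Fix a generically free module $W$.

\begin{Prop}\label{Prop:reducible}
Every generically free $G$-module $V$ of sufficiently large dimension satisfies
$V\sim W\oplus\C^{\dim V-\dim W}$.
\end{Prop}
\begin{proof}
By (\ref{eq:swap}), it is enough to show that $V\sim V'\oplus\C^r$ for a module $V'$ and some
$r\geqslant\dim W$. Such a module $V'$ is automatically generically free.

Apply Theorem \ref{Thm:1} to all quotient groups of $G$. We get a number $d$ such that every
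irreducible module of dimension greater than $d$ is equivariantly birational to a module with a
summand $\C^{\dim W}$. If $V$ has such an irreducible summand, we are done.

Otherwise the irreducible summands of $V$ belong to a finite list, and $V$ is given by its vector
of multiplicities. By Dickson's lemma, the set of vectors that give generically free modules has
finitely many minimal elements. So $V=V'\oplus V''$, where $V'$ is generically free and of bounded
dimension. Lemma \ref{Lem:noname} gives $V\sim V'\oplus\C^{\dim V''}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:2}]
The first assertion is immediate from Proposition \ref{Prop:reducible}. The implication
(b)$\Rightarrow$(a) holds because there are infinitely many generically free modules.

If (a) holds, choose $W$ such that $\C(W)^G$ becomes rational after adjoining $r$ variables. For
$\dim V$ large, $\C(V)^G$ is obtained from $\C(W)^G$ by adjoining $\dim V-\dim W\geqslant r$
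variables. This proves (b).
\end{proof}

\section{Some examples}\label{SECTION_Examples}
The following remark lets us pass from modules to their projectivizations. Let $G$ have center
$\C^\times$ and derived subgroup $G'$, and let $W$ be a generically free $G$-module. Since
$G/G'\cong\C^\times$, Hilbert's Theorem 90 shows that $\C(W)^{G'}$ is purely transcendental over
$\C(W)^G$. So $\C(W)^G$ is stably rational if $G'$ satisfies condition (a) of Theorem
\ref{Thm:2}. In that case, by Theorem \ref{Thm:1}, the field $\C(\PP(V))^{G'}=\C(V)^G$ is rational
for all large faithful irreducible $G$-modules $V$.

\begin{Ex}[Proof of Corollary \ref{Cor:1}]
Let $V$ be the space of forms of degree $d$ in $n$ variables and $G$ the image of $\GL_n$ in
$\GL(V)$. The function field of the moduli space is $\C(V)^G$. The group $G$ is the quotient of
$\SL_n\times\C^\times$ by the subgroup $\{(\zeta,\zeta^{-d})\mid\zeta^n=1\}$, so it depends only on
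$d$ modulo $n$. Theorem \ref{Thm:1}, applied to these finitely many groups, gives the first
assertion of the corollary.

The group $G'$ is the quotient of $\SL_n$ by its central subgroup of order $\gcd(n,d)$. It is
$\SL_n$ in case (a) and $\PGL_n$ with $n\mid420$ in case (b). In case (c) the only further
possibility is $n=4$, $\gcd(n,d)=2$, where $G'\cong\SO_6$. All these groups satisfy condition (a) of
Theorem \ref{Thm:2}. In particular, the moduli spaces of surfaces in $\PP^3$ and of threefolds in
$\PP^4$ are rational in every sufficiently large degree.
\end{Ex}

\begin{Ex}
Let $G$ be one of the groups $\SL_3$, $\SL_4$, $\SL_5$, $\SL_7$, $\SO_{2n+1}$, $G_2$,
$\SL_2\times\SL_2$. Every quotient group of $G$ is a direct product of groups listed after Theorem
\ref{Thm:2}, and so satisfies condition (a). Hence both $\C(V)^G$ and $\C(\PP(V))^G$ are rational for
all but finitely many irreducible $G$-modules $V$. For the last group this covers the curves of
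bidegree $(a,b)$ on $\PP^1\times\PP^1$ for all but finitely many pairs $(a,b)$. The pairs with $ab$
even and $a\ne b$ were treated in \cite{Ma}.
\end{Ex}

\begin{Ex}
We return to the embedding problem of \cite{Losev}, now for a family of orbits. Let $Y$ be a
generically free $G$-variety. Then every faithful irreducible module $V$ of sufficiently large
dimension contains a $G$-stable subvariety equivariantly birational to $Y$.

Indeed, by Theorem \ref{Thm:1}, a dense stable open subset $\Omega\subset W\oplus\C^r$ embeds into
$V$. We may assume that $G$ acts freely on $\Omega$, and that $r$ is so large that $\C(Y)^G$ has
generators $f_1,\ldots,f_r$. Fix a general point $y\in Y$ and a point $(w,a)\in\Omega$. By Lemma
\ref{Lem:noname}, there is an equivariant rational map $\psi:Y\dashrightarrow W$ with $\psi(y)=w$.
After adding constants to the $f_i$, the map $(\psi,f_1,\ldots,f_r)$ sends $y$ to $(w,a)$. So it sends
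a dense open subset of $Y$ into $\Omega$. It separates general orbits and is injective on each of
them. Hence it is birational onto its image.
\end{Ex}

\end{document}
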